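\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sol}{\mathbb{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
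\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Sing}{Sing}

\title[Alexander modules and Mordell--Weil ranks]{Characteristic Cycles, Alexander Modules and Mordell--Weil Ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14J27, 14H50, 14F10, 32S60, 11G05}

\begin{document}

\begin{abstract}
Let $E$ be a non-constant elliptic curve over $\C(x_1,\dots,x_n)$, where $n\geq 2$. We bound the rank of $E$ linearly in terms of the largest order of vanishing of its Weierstrass coefficients in codimension two. In particular, if the Weierstrass model has canonical singularities, the rank is less than $11000$, whatever the degree of the discriminant. The proof rests on an inequality between the first and second intersection cohomology of a local system on a plane curve complement, which we derive from the purity of characteristic varieties of $\cD$-modules. As a second application, we obtain a bound of optimal order for twisted Alexander invariants of plane curves with arbitrary singularities.
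\end{abstract}

\maketitle

\section{Introduction}

Let $C\subset\PP^2$ be a reduced complex curve of degree $d$, and set $\U=\PP^2\setminus C$. Much of the work on $\U$ since Zariski concerns the groups $H^1(\U,\VV)$, where $\VV$ is a local system. If $\VV$ has rank one and monodromy $\lambda\neq1$ around every component of $C$, the dimension of this group is the multiplicity of $\lambda$ as a root of the Alexander polynomial. Libgober \cite{Li} showed that this polynomial divides the product of the local ones. Divisibility theorems for hypersurfaces with arbitrary singularities were then proved by Maxim \cite{Ma}, and by Liu \cite{Liu} using nearby cycles. Such results locate the roots well. They say much less about the multiplicities, a question raised in \cite[Section 5.3]{Liu}, because they add up contributions from all the singular points.

The question has an arithmetic form. Every elliptic curve $E$ over $\C(\PP^n)$ has an equation
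\begin{equation}\label{1.1}
y^2=x^3+Ax+B,
\end{equation}
where $A$ and $B$ are forms of degrees $4k$ and $6k$, and no non-constant form $g$ satisfies both $g^4\mid A$ and $g^6\mid B$. The curve is non-constant exactly when $k\geq1$. Equation (\ref{1.1}) defines the minimal Weierstrass model $W\to\PP^n$. For $n=2$, $A=0$, and $B=0$ an irreducible curve with nodes and cusps, Cogolludo-Agust\'in and Libgober \cite{CL} proved that the rank of $E$ is the degree of the Alexander polynomial of that curve. In general, the Mordell--Weil group modulo torsion embeds in $H^1(\U,\VV)$, where $C$ is the discriminant and $\VV$ is the rank two local system of periods. Its monodromy is infinite unless the $j$-invariant is constant.

Restriction to a very general line and the Shioda--Tate formula give
\begin{equation}\label{1.2}
\rank E\leq 10k-2.
\end{equation}
The improvements for cuspidal curves in \cite{CL} and \cite{Kl} are still linear in $k$. Hulek and Kloosterman \cite{HK} gave a method for computing the rank. More recently, Grassi, Miranda, Paranjape, Srinivas and Weigand \cite{GMPSW} obtained uniform bounds under global hypotheses on the total space, for instance the bound $28$ for Calabi--Yau threefolds. For a Weierstrass model over $\PP^2$, the Calabi--Yau condition forces $k=3$.

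Our aim is to show that, over a base of dimension at least two, no restriction on $k$ is needed. The rank is controlled by the worst single singular point, however many singular points there are. Set
$$M(E)=\max\Big\{1,\ \max_{Z}\min\Big(\frac{\mult_Z A}{4},\frac{\mult_Z B}{6}\Big)\Big\},$$
where $Z$ runs over the irreducible subvarieties of codimension two in $\PP^n$.

\begin{thm}\label{t1.1}
Let $E$ be a non-constant elliptic curve over $\C(\PP^n)$, with $n\geq2$.
\begin{enumerate}
\item[(a)] If $W$ has canonical singularities, then $\rank E<11000$.
\item[(b)] In all cases, $\rank E<7\cdot10^5\,M(E)$.
\end{enumerate}
\end{thm}

We now describe the contents section by section.

In section 2, we attach to an irreducible local system $\VV$ of rank $\rho$ on $\U$ its conductor $b\leq\rho d$ and the numbers $h^j(\VV)=\dim IH^j(\PP^2,\VV)$. We also define \emph{systems of integrals} for $\VV$ (Definition \ref{d2.4}). Elliptic logarithms of rational points form such a system, and so do the primitives of holomorphic one-forms on a covering of the plane.

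In section 3, we prove the inequality from which the other results follow. It makes no assumption on the singularities of $C$.

\begin{thm}\label{t1.2}
Assume that $\VV$ has a system of $r$ integrals with values in a vector bundle $\cB$, and that on a general line $\cB^\vee$ is a sum of line bundles of degree at least $k>0$. If $\beta\geq\max(\rho,b/k)$, then
$$(r-4\beta^2)\,h^2(\VV)\leq 2\beta(\rho+1)\,b^2.$$
\end{thm}

The idea is as follows. Since $\cB$ is very negative, the jets of the integrals span a space whose dimension grows only linearly with the order. If $r$ is large, the integrals therefore satisfy a non-holonomic system of differential equations whose characteristic hypersurface has small degree. By purity, this hypersurface contains the characteristic variety of the intersection complex of $\VV$. The index theorem then shows that $h^2(\VV)$ is small.

In section 4, we apply this to elliptic curves. Let $p_g$ be the geometric genus of a resolution of $W$.

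\begin{thm}\label{t1.3}
Every non-constant elliptic curve $E$ over $\C(\PP^2)$ satisfies
$$p_g\cdot\rank E\leq 5472\,k^2.$$
\end{thm}

In section 5, we bound $p_g$ from below and deduce Theorem \ref{t1.1}.

In section 6, we return to Alexander modules and their versions twisted by representations of finite groups.

\begin{thm}\label{t1.4}
Let $C$ be any reduced plane curve of degree $d$, and let $\VV$ be an irreducible local system of rank $\rho$ on $\U$ with finite monodromy. Then
$$h^1(\VV)\cdot h^2(\VV)\leq 6000\,\rho^4d^2.$$
\end{thm}

For fixed $\rho$, the usual estimates $h^1=O(d)$ and $h^2=O(d^2)$ give only $O(d^3)$. The exponent $2$ is optimal (Example \ref{e6.2}).

Several ingredients are classical. The use of differential operators that kill the periods is due to Manin \cite{Man}. The degree count on jets is of Wronskian type, as in \cite{Pe}. Lemmas \ref{l3.3} and \ref{l3.4} are two-variable versions of Green's restriction theorem and of Gotzmann persistence \cite{Gr}, the latter in the form of Cartan's involutive systems.

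\medskip
\textbf{Note.} We have not tried to optimize the constants. We do not know whether $M(E)$ can be removed from (b) for curves that are not pulled back from $\C(t)$. Removing it for all $E$ would imply that ranks over $\C(t)$ are bounded, which we do not claim.

\section{Preliminaries}

\subsection{Local systems}
Write $X=\PP^2$ and $K=\C(X)$. The degree of a coherent sheaf on $X$ is the degree of its first Chern class. It equals the degree of its restriction to a general line, torsion included.

Let $C\neq\emptyset$ have irreducible components $C_i$ of degrees $d_i$. Let $d_i^*$ be the class of $C_i$, that is, the number of its tangent lines through a general point. In sections 2 and 3, $\VV$ is an irreducible complex local system of rank $\rho$ on $\U$ whose local monodromy $T_i$ around each $C_i$ is non-trivial. Set
$$a_i=\rank(T_i-1),\qquad b=\sum_i a_id_i.$$
We call $b$ the \emph{conductor}. It satisfies $d\leq b\leq\rho d$. The dual $\VV^\vee$ has the same numbers $a_i$, and $h^j(\VV^\vee)=h^{4-j}(\VV)$.

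\subsection{The characteristic cycle}
Let $\cD$ be the sheaf of algebraic differential operators on $X$, let $\cD_j$ be its order filtration, and let $\cD_K$ be its generic stalk. We regard $\cD_K$-modules as constant sheaves in the Zariski topology.

Let $\cV$ be the algebraic flat bundle on $\U$ with regular singularities whose horizontal sections form $\VV^\vee$ (see \cite{De1}). Its generic stalk $V$ is a simple $\cD_K$-module. The minimal extension $\cL\subset V$ is a simple holonomic $\cD$-module, and its de Rham complex is the intersection complex of $\VV^\vee$ (see \cite{HTT}). Its characteristic cycle is
$$\rho\,[T^*_XX]+\sum_i a_i\,[T^*_{C_i}X]+\sum_{p\in\Sigma}m_p\,[T^*_pX],$$
where $\Sigma\subset\Sing C$ and $m_p>0$. Put $m_p=0$ for $p\notin\Sigma$.

\begin{lem}\label{l2.1}
We have $h^1(\VV)\leq b-2\rho$ and
$$h^2(\VV)\leq\sum_i a_i\tau_i,\qquad\text{where }\ \tau_i=d_i^*+\sum_{p\in\Sigma}\mult_pC_i.$$
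Moreover $\tau_i\leq d_i(d-1)$, so that $h^2(\VV)\leq b^2$.
\end{lem}

\begin{proof}
For a general line $\ell$, the map $\pi_1(\ell\cap\U)\to\pi_1(\U)$ is onto. Hence $IH^1(X,\VV)$ embeds in $IH^1(\ell,\VV)$, which has dimension $b-2\rho$. By duality $h^3\leq b-2\rho$ as well, and $h^0=h^4=0$.

By Kashiwara's local index formula \cite{Ka}, the stalk at $p$ of the intersection complex of $\VV^\vee$ has Euler characteristic
$$\chi_p=\rho-\sum_i a_i\mult_pC_i+m_p .$$
This stalk has cohomology only in degrees $0$ and $1$, so $\chi_p\leq\rho$. Thus $m_p\leq\sum_i a_i\mult_pC_i$. By the Riemann--Hurwitz formula, the integral of $p\mapsto\mult_pC_i$ against the Euler characteristic is $2d_i-d_i^*$. Integrating $\chi_p$ therefore gives
\begin{equation}\label{2.1}
h^2-h^1-h^3=3\rho-2b+\sum_i a_id_i^*+\sum_p m_p ,
\end{equation}
and the bound on $h^2$ follows.

Finally, let $q$ be a general point. The polar curve of $C$ with respect to $q$ has degree $d-1$ and contains no $C_i$. It passes through $\Sing C$, and through the $d_i^*$ smooth points of $C$ on $C_i$ whose tangent line contains $q$. B\'ezout's theorem gives $\tau_i\leq d_i(d-1)$.
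\end{proof}

We identify the projectivized cotangent bundle of $X$ with the flag variety
$$\Phi=\{(p,l)\in X\times X^\vee\mid p\in l\},\qquad \pi:\Phi\to X.$$
Let $H$ and $H^\vee$ be the two hyperplane classes. Then $\pi_*\cO(iH+iH^\vee)=\Sym^iT_X$. An effective divisor $D$ on $\Phi$ is cut out by a form $w(p,l)$ of some bidegree $(n,m)$, with $n,m\geq0$. We set $\nu(D)=n+m$.

\begin{lem}\label{l2.2}
If $D$ contains the projectivization of $\Ch(\cL)$, then $h^2(\VV)\leq(\rho+1)\,b\,\nu(D)$.
\end{lem}

\begin{proof}
For a general point $q$, consider the form $w_q(p)=w(p,p\times q)$ of degree $\nu(D)$, where $p\times q$ is the line joining $p$ and $q$. It vanishes on $\Sigma$, and at the smooth points of $C$ whose tangent line contains $q$.

If $\pi^{-1}(C_i)\not\subset D$, then $w_q$ does not vanish identically on $C_i$, and B\'ezout's theorem gives $\tau_i\leq d_i\nu(D)$. The remaining components have total degree at most $n\leq\nu(D)$. For them we use $a_i\tau_i\leq\rho d_i(d-1)\leq\rho\,b\,d_i$. Now apply Lemma \ref{l2.1}.
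\end{proof}

We will use the following case of the purity theorem of Gabber and Kashiwara.

\begin{thm}[{\cite[Theorem 2.3.3]{HTT}}]\label{t2.3}
Let $\cM$ be a coherent $\cD$-module on $X$ with $\Ch(\cM)\neq T^*X$. Then $\cM$ has a holonomic (possibly zero) submodule $\cM_1$ such that every irreducible component of $\Ch(\cM/\cM_1)$ has dimension three.
\end{thm}

\subsection{Systems of integrals}

\begin{definition}\label{d2.4}
Let $\cB$ be a vector bundle on $X$. A \emph{system of $r$ integrals} for $\VV$ with values in $\cB$ consists of an exact sequence of local systems on $\U$,
$$0\to\VV\to\Sol\to\C^r\to0,$$
and a $\C$-linear map $\mathrm{ev}$ from $\Sol$ to the sheaf of holomorphic sections of $\cB|_\U$. We require:
\begin{enumerate}
\item[(i)] The connecting map $\C^r\to H^1(\U,\VV)$ is injective, and $\mathrm{ev}|_\VV\neq0$.
\end{enumerate}
We also require that all but finitely many points of $C$ have a coordinate neighbourhood $\Omega$, with $C\cap\Omega=\{u=0\}$, such that:
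\begin{enumerate}
\item[(ii)] On $\Omega\setminus C$ there is a splitting $\C^r\to\Sol$ whose image is sent by $\mathrm{ev}$ to sections that extend holomorphically to $\Omega$.
\item[(iii)] On sectors of $\Omega\setminus C$, the sections in $\mathrm{ev}(\VV)$ are $O(|u|^{-1+\epsilon})$ for some $\epsilon>0$.
\end{enumerate}
\end{definition}

\section{Bounding the Characteristic Variety by Differential Operators}

Throughout this section we keep the hypotheses of Theorem \ref{t1.2}, and we set $\cA=\cB^\vee$. Let $\cN$ be the algebraic flat bundle with regular singularities attached to $\Sol^\vee$, and let $N$ be its generic stalk. We have exact sequences
$$0\to\cO_\U^r\to\cN\to\cV\to0,\qquad 0\to K^r\to N\to V\to0 .$$
We claim that
\begin{equation}\label{3.1}
\text{every proper $\cD_K$-submodule of $N$ is contained in $K^r$.}
\end{equation}
Indeed, a submodule not contained in $K^r$ maps onto $V$. Its annihilator is then a local subsystem of $\Sol$ that meets $\VV$ trivially, and such a subsystem is zero by (i).

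The transpose of $\mathrm{ev}$ is a holomorphic map $s:\cA|_\U\to\cN$. By (ii) and (iii) it has moderate growth along $C$ outside a finite set, so it is algebraic \cite{De1}. Define coherent subsheaves of the constant sheaf $N$ on $X$ by
$$\cF_j=\cD_j\cdot s(\cA),\qquad \cF_{-1}=0.$$
Let $N_j$ be the generic stalk of $\cF_j$, and set
$$G_j=N_j/N_{j-1},\qquad c_j=\dim_KG_j.$$
By (i), $N_0\not\subset K^r$. Hence $\bigcup_jN_j=N$ by (\ref{3.1}), and $\sum_jc_j=r+\rho$.

\subsection{Two degree estimates}

\begin{lem}\label{l3.1}
For $j\geq\rho-1$, we have $\deg\cF_j\leq(j+1)b$.
\end{lem}

\begin{proof}
We bound separately the kernel and the image of $\cF_j\to V$.

A local section of $\cF_j\cap K^r$ has no pole on $\U$, because $\cF_j|_\U\subset\cN$. On $\Omega\setminus C$, the splitting in (ii) gives a horizontal projection $\cN\to\cO^r$ which is the identity on $\cO^r$. It sends $s(\cA)$ to functions holomorphic on $\Omega$. It commutes with differential operators, so the same holds for $\cF_j$. Thus the sections of $\cF_j\cap K^r$ have no pole along $C$ either. It follows that $\cF_j\cap K^r\subset\cO_X^r$, and this sheaf has degree at most $0$.

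On $X\setminus\Sing C$, let $\overline\cV$ be the logarithmic extension of $\cV$ whose residues have eigenvalues with real part in $(-1,0]$. The residue $R_i$ along $C_i$ has rank $a_i$. Hence
$$\deg\overline\cV=-\sum_i d_i\operatorname{Re}\operatorname{tr}R_i\leq b.$$
At the generic point of $C_i$, the quotient $\cD_1\overline\cV/\overline\cV$ has length $\rank R_i=a_i$. Vector fields tangent to $C_i$ preserve $\overline\cV$, so each quotient $\cD_{j+1}\overline\cV/\cD_j\overline\cV$ is the image of the preceding one under a transversal vector field. Therefore $\deg\cD_j\overline\cV\leq(j+1)b$.

By (iii), the image of $\cF_j$ in $V$ lies in $\cD_j\overline\cV$. Since $V$ is simple, the rank of this image increases strictly with $j$ until it reaches $\rho$. So for $j\geq\rho-1$ it has full rank, and its degree is at most $(j+1)b$.
\end{proof}

\begin{lem}\label{l3.2}
Let $\cG=\bigoplus_i\cG_i$ be a graded quotient module of $\Sym T_X\otimes\cA$.
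\begin{enumerate}
\item[(a)] $\deg\cG_i\geq k\rank\cG_i$.
\item[(b)] If the support of $\cG$ in $\Phi$ is a proper subset containing a reduced divisor $D$, then $\deg\cG_i\geq(i+1-\rank\cG_i)\,\nu(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Restrict to a general line $\ell$. There
$$\Sym^iT_X|_\ell=\cO(2i)\oplus\cO(2i-1)\oplus\dots\oplus\cO(i),\qquad \cA|_\ell=\bigoplus_t\cO(k_t),$$
with $k_t\geq k$. This gives (a).

For (b), filter $\cG|_\ell$ by the submodules generated by the first $t$ summands of $\cA|_\ell$. The successive quotients have the form $(\Sym T_X|_\ell/I_t)\otimes\cO(k_t)$, where the $I_t$ are non-zero homogeneous ideals. Let $D_t$ be the reduced divisorial part of the zero set of $I_t$ in the surface $\pi^{-1}(\ell)$. Write $D_t\sim n_tH+m_tH^\vee$, and put
$$\nu_t=D_t\cdot H^\vee=n_t+m_t\geq0.$$
By Bertini's theorem $D|_{\pi^{-1}(\ell)}$ is reduced, so it is at most $\sum_tD_t$. As $H^\vee$ is nef, we get $\nu(D)\leq\sum_t\nu_t$.

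The degree $i$ part $I_{t,i}$ of $I_t$ lies in
$$\pi_*\cO(iH+iH^\vee-D_t)=\Sym^{i-m_t}T_X|_\ell\otimes\cO(m_t-n_t).$$
The summands of this bundle have degrees $2i-\nu_t,\,2i-1-\nu_t,\dots$. If $I_{t,i}$ has rank $e_t$, its degree is at most the sum of the first $e_t$ of these numbers. Comparing with the summands of $\Sym^iT_X|_\ell$, we obtain
$$\deg\big(\Sym^iT_X|_\ell/I_{t,i}\big)\geq e_t\nu_t .$$
Twisting by $\cO(k_t)$ does not decrease the degree, and $e_t\geq\max(0,\,i+1-\rank\cG_i)$. Summing over $t$ gives (b).
\end{proof}

Apply Lemma \ref{l3.2}(a) to $\bigoplus_i\cF_i/\cF_{i-1}$. Together with Lemma \ref{l3.1}, this gives
\begin{equation}\label{3.2}
c_0+\dots+c_j\leq\beta(j+1)\qquad\text{for } j\geq\rho-1 .
\end{equation}

\subsection{A non-holonomic module}
Given affine coordinates on $\C^2\subset X$, let $\partial_1,\partial_2$ be the coordinate vector fields and $\xi_1,\xi_2$ their symbols. Then $G=\bigoplus_jG_j$ is a graded $K[\xi_1,\xi_2]$-module generated by $G_0$.

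\begin{lem}\label{l3.3}
Assume $r>4\beta^2$. After a linear change of coordinates, there is an integer $J>r/\beta-2\beta$ such that $c_J>0$ and $\xi_1:G_J\to G_{J+1}$ is bijective.
\end{lem}

\begin{proof}
Let $j_0$ be the least index with $c_{j_0}\leq j_0$. If $j_0\geq\rho$, then (\ref{3.2}) for $j=j_0-1$ gives $j_0(j_0+1)/2\leq\beta j_0$. Since $\beta\geq\rho$, we have $j_0\leq2\beta-1$ in all cases.

Suppose that $(G/\xi G)_{j_0}\neq0$ for $j_0+1$ pairwise non-proportional linear forms $\xi$ with constant coefficients. Each $\xi$ gives a non-zero linear functional on $G_{j_0}$. Its pull-back to $K[\xi_1,\xi_2]_{j_0}\otimes G_0$ is the evaluation at the zero of $\xi$, tensored with a non-zero functional on $G_0$. Evaluations at $j_0+1$ distinct points are independent on binary forms of degree $j_0$. So $c_{j_0}\geq j_0+1$, a contradiction.

We may thus assume that $(G/\xi_1G)_{j_0}=0$. Then $G/\xi_1G$ vanishes in all higher degrees. So $\xi_1:G_j\to G_{j+1}$ is onto for $j\geq j_0$, and $j_0\geq c_{j_0}\geq c_{j_0+1}\geq\cdots$.

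Let $j_1$ be the last index with $c_{j_1}>0$. By (\ref{3.2}), we have $r+\rho\leq\beta\max(j_1+1,\rho)$. Since $r>\beta\rho$, this gives $j_1+1>r/\beta>4\beta$. Let $i\geq j_0$ be the least index such that $c_i>c_{i+1}>\dots>c_{j_1}$. Then $j_1-i\leq c_i-1\leq2\beta-2$. In particular $i>j_0$, so $c_{i-1}=c_i$. Take $J=i-1$.
\end{proof}

Fix such an integer $J$. Note that $J>2\beta>\rho$. The next lemma says that the differential equations of order at most $J+1$ satisfied by the integrals form an involutive system.

\begin{lem}\label{l3.4}
There is a $\cD_K$-module $\widetilde N$, containing $N_{J+1}$ as a $K$-subspace, with the following properties.
\begin{enumerate}
\item[(a)] The operators $\partial_1,\partial_2$ act on $N_J\subset\widetilde N$ as they do in $N$. The identity of $N_{J+1}$ extends to a $\cD_K$-linear map $\varphi:\widetilde N\to N$.
\item[(b)] The dimension of $\cD_jN_0\subset\widetilde N$ grows at most linearly with $j$.
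\item[(c)] Every $\cD_K$-submodule of $\widetilde N$ of finite dimension over $K$ lies in $N_{J-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $R=K[\partial_1]\subset\cD_K$. Define $\widetilde N$ as the quotient of $R\otimes_KN_J$ by the $R$-submodule generated by the elements
$$\delta(v)=\partial_1\otimes v-1\otimes\partial_1v,\qquad v\in N_{J-1}.$$
The map $\delta$ is $K$-linear, so this submodule consists of the sums $\sum_{i\leq e}\partial_1^i\delta(v_i)$. The leading term of such a sum is $\partial_1^{e+1}\otimes v_e$. Choosing a complement $N_J=N_{J-1}\oplus Q$, we therefore get
\begin{equation}\label{3.3}
\widetilde N=N_{J-1}\oplus(R\otimes_KQ).
\end{equation}

Define $\varphi(P\otimes v)=Pv$. The subspace $N_J+\partial_1N_J$ of $\widetilde N$ has dimension $\dim N_J+c_J$. By Lemma \ref{l3.3}, $\varphi$ maps it isomorphically onto $N_{J+1}$. We use this isomorphism to regard $N_{J+1}$ as a subspace of $\widetilde N$.

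For $P\in R$ and $v\in N_J$, set
$$\partial_2(P\otimes v)=[\partial_2,P]\otimes v+P\cdot(\partial_2v)\in\widetilde N,$$
where $\partial_2v\in N_{J+1}\subset\widetilde N$. By the Leibniz rule, this is well defined on $R\otimes_KN_J$, and it satisfies $\partial_2(Pz)=[\partial_2,P]z+P\partial_2z$. It sends $\delta(v)$ to $\partial_1\partial_2v-\partial_2\partial_1v$, computed in $N_{J+1}$, which is zero. Hence $\partial_2$ descends to $\widetilde N$ and makes it a $\cD_K$-module. This proves (a).

Both $\partial_1$ and $\partial_2$ raise the order in (\ref{3.3}) by at most one, which gives (b). Suppose that the component of $z$ in $R\otimes_KQ$ is non-zero, of order $e$. Then that of $\partial_1^iz$ has order $e+i$, so $z$ generates a module of infinite dimension. This gives (c).
\end{proof}

\subsection{Proof of Theorem \ref{t1.2}}
We may assume $r>4\beta^2$. Consider the coherent $\cD$-module
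$$\cM=\cD\cdot\cF_0\subset\widetilde N,$$
with its good filtration $\cD_j\cF_0$. By Lemma \ref{l3.4}(a), its graded pieces in degrees $i\leq J+1$ are the sheaves $\cF_i/\cF_{i-1}$. By Lemma \ref{l3.4}(b), $\Ch(\cM)\neq T^*X$.

Let $\cM_1\subset\cM$ be given by Theorem \ref{t2.3}. It is holonomic, so its generic stalk has finite dimension, and lies in $N_{J-1}$ by Lemma \ref{l3.4}(c). Since $c_J>0$, the image of this stalk under $\varphi$ is a proper submodule of $N$. By (\ref{3.1}) it lies in $K^r$. Hence the composite $\cM\to N\to V$ factors through $\cM/\cM_1$.

The image of this composite is a non-zero $\cD$-submodule of $V$. It has the same generic stalk as $\cL$, so it meets $\cL$ non-trivially. As $\cL$ is simple, the image contains $\cL$. Therefore
$$\Ch(\cL)\subset\Ch(\cM/\cM_1)\subset\Ch(\cM).$$
The middle term is conic of pure dimension three. Let $D\subset\Phi$ be its projectivization, a reduced divisor.

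Apply Lemma \ref{l3.2}(b) to the graded module of $\cM$, and sum over $0\leq i\leq J+1$. Using (\ref{3.2}) and Lemma \ref{l3.1}, we get
$$\Big(\frac{(J+2)(J+3)}{2}-\beta(J+2)\Big)\nu(D)\leq\deg\cF_{J+1}\leq(J+2)\,b .$$
Since $J>r/\beta-2\beta$, it follows that
$$\nu(D)\leq\frac{2b}{J+3-2\beta}\leq\frac{2\beta b}{r-4\beta^2}.$$
Lemma \ref{l2.2} now gives the theorem. \qed

\section{Mordell--Weil Groups and the Geometric Genus}

In this section $n=2$ and $k\geq1$. Let $C$ be the reduced zero set of $\Delta=4A^3+27B^2$. Let $\HH_\Z$ be the local system on $\U$ formed by the first homology groups of the fibres of $W$, and set $\HH=\HH_\Z\otimes\C$.

By minimality, the local monodromy $T_i$ of $\HH$ is non-trivial for every $i$. The rank of $T_i-1$ is $1$ for multiplicative reduction. It is $2$ for additive reduction, and then $\ord_{C_i}\Delta\geq2$. So the conductor of $\HH$ is at most $\deg\Delta=12k$.

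The dualizing sheaf of $W$ is the pull-back of $\cO(k-3)$. Hence
\begin{equation}\label{4.1}
p_g\leq\tfrac12(k-1)(k-2),
\end{equation}
with equality when $W$ has canonical singularities.

\begin{lem}\label{l4.1}
We have $h^2(\HH)\geq2p_g$.
\end{lem}

\begin{proof}
Take a projective resolution $\widetilde W\to W$ that is an isomorphism over $\U$, and let $g:\widetilde W\to X$ be the projection. By the decomposition theorem \cite{BBD}, $H^3(\widetilde W)$ is the direct sum of $H^3(X)=0$, $IH^2(X,\HH)$, $H^1(X)=0$, and the cohomology of complexes supported on $C$. So the restriction map
$$H^3(\widetilde W)\to H^3(g^{-1}\U)$$
has rank at most $h^2(\HH)$. By \cite[Corollaire 8.2.8]{De2}, its kernel is spanned by the Gysin images of the first cohomology of resolutions of the components of $g^{-1}(C)$. The kernel thus has Hodge types $(2,1)$ and $(1,2)$, and $H^{3,0}\oplus H^{0,3}$ injects.
\end{proof}

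\subsection{Elliptic logarithms}
The smooth locus $W^\circ$ of $W\to X$ is a group scheme over $X$, with Lie algebra $\cB=\cO(-k)$. The exponential map $\cB\to W^\circ$ is a surjective local biholomorphism, and over $\U$ its kernel is $\HH_\Z$.

Let $P_1,\dots,P_r\in E(K)$ be independent. After replacing them by non-zero multiples, we may assume that they lie in the identity component of the N\'eron model at the generic point of each $C_i$. By minimality, they are then sections of $W^\circ$ outside a finite subset of $X$.

Let $\Sol_\Z$ be the sheaf of pairs $(y,m)$, where $m\in\Z^r$ and $y$ is a holomorphic section of $\cB$ with $\exp y=\sum m_jP_j$. Set $\mathrm{ev}(y,m)=y$. We obtain an exact sequence of local systems
\begin{equation}\label{4.2}
0\to\HH_\Z\to\Sol_\Z\to\Z^r\to0 .
\end{equation}
The sequence and $\mathrm{ev}$ are defined at first outside a finite subset of $\U$. They extend over it, by Hartogs' theorem in the case of $\mathrm{ev}$.

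\begin{lem}\label{l4.2}
The complexification of (\ref{4.2}) satisfies conditions (i)--(iii) of Definition \ref{d2.4}.
\end{lem}

\begin{proof}
Near a general point of $C$, each $P_j$ is a section of $W^\circ$ and has a holomorphic logarithm. This is (ii).

Put $\sigma=\max(|A|^{1/4},|B|^{1/6})$. By minimality, $\sigma\geq c|u|^{5/6}$ for some $c>0$ near a general point of $C$. The periods of $dx/y$ are $\sigma^{-1}$ times those of the curve with coefficients $(A/\sigma^4,B/\sigma^6)$. The latter grow at most logarithmically on sectors. This gives (iii).

For (i), it suffices to show that $\Z^r\to H^1(\U,\HH_\Z)$ is injective. If $m$ lies in the kernel, then $\sum m_jP_j$ has a single-valued logarithm $y$ on $\U$. By (ii) and (iii), $y=O(|u|^{-1+\epsilon})$ along $C$. So $y$ extends to a global section of $\cO(-k)$. Hence $y=0$, and $m=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t1.3}}
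Assume first that the $j$-invariant is not constant. The monodromy group then has finite index in $SL_2(\Z)$, so $\HH$ is irreducible. Apply Theorem \ref{t1.2} with $\rho=2$, $b\leq12k$ and $\beta=12$. With Lemma \ref{l4.1}, this gives
$$(r-576)\cdot2p_g\leq72\,(12k)^2 .$$
Since $p_g\leq k^2/2$, we obtain $rp_g\leq(5184+288)k^2=5472k^2$.

Assume now that the $j$-invariant is constant. The Hodge decomposition is then flat, so $\HH=\VV\oplus\overline\VV$, where $\VV$ has rank one and $\mathrm{ev}$ kills $\overline\VV$. The classes of the $P_j$ span an $r$-dimensional subspace of $H^1(\U,\HH)$ that is stable under conjugation. Its projection to $H^1(\U,\VV)$ therefore has dimension $r'\geq r/2$. Divide $\Sol$ by $\overline\VV$, and restrict to a suitable subspace $\C^{r'}\subset\C^r$. This gives a system of $r'$ integrals for $\VV$.

All the bad reduction is additive, so $b=d\leq6k$. Also $h^2(\VV)\geq p_g$ by Lemma \ref{l4.1}. Theorem \ref{t1.2} with $\beta=6$ gives $(r'-144)p_g\leq864k^2$. Hence $rp_g\leq2r'p_g\leq1872k^2$. \qed

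\section{Boundedness Results}

\subsection{The colength of a multiplier ideal}
Non-canonical singularities of $W$ lower $p_g$, and the next lemma limits the loss. We write $\cJ(\Theta)$ for the multiplier ideal of a $\Q$-divisor $\Theta$ (see \cite[Chapter 9]{La}).

\begin{lem}\label{l5.1}
Let $\Theta$ be an effective $\Q$-divisor of degree $k$ on $\PP^2$, with coefficients at most $5/6$. Let $M\geq1$, and assume $\mult_p\Theta\leq M$ for all $p$. Then $\cJ(\Theta)$ has colength at most
$$\Big(1-\frac1{30M}\Big)\frac{k^2}{2}.$$
\end{lem}

\begin{proof}
\emph{Step 1.} Let $\phi(w)=\frac12w(w-1)+\frac12\{w\}(1-\{w\})$, where $\{w\}$ is the fractional part. This is the piecewise linear function equal to $\binom w2$ at the integers. We claim that, if $0\leq\theta_i\leq5/6$ and $w=\sum\theta_i$ lies in $[1,M]$, then
\begin{equation}\label{5.1}
\phi(w)\leq\Big(1-\frac1{30M}\Big)\sum_{i<j}\theta_i\theta_j .
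\end{equation}
To see this, put
$$\gamma=2\sum_{i<j}\theta_i\theta_j-2\phi(w)=\sum_i\theta_i(1-\theta_i)-\{w\}(1-\{w\}).$$
For fixed $w\leq5/3$, the number $\gamma$ is smallest for the two weights $5/6$ and $w-5/6$. So $\gamma\geq\frac13(\frac{11}6-w)\geq\frac1{18}\geq\frac w{30}$. For $w\geq5/3$, we have $\{w\}(1-\{w\})\leq\frac{2w}{15}$, so $\gamma\geq\frac w6-\frac{2w}{15}=\frac w{30}$. In both cases $\gamma\geq w^2/(30M)$. Since $w^2\geq2\sum_{i<j}\theta_i\theta_j$, this proves (\ref{5.1}).

\emph{Step 2.} The ideal $\cJ(\Theta)$ is trivial away from the singular points of the support of $\Theta$. Choose general affine coordinates $(u,v)$ on $\PP^2$. Let $p$ be one of these singular points, translated to the origin, and let $\lambda_p$ be the colength of $\cJ(\Theta)$ at $p$.

Substitute $u=t^e$, with $e$ sufficiently divisible. The pull-back $\Theta'$ of the germ of $\Theta$ consists of smooth branches $v=z_i(t)$. Their coefficients satisfy $\theta_i\leq5/6$ and $\sum\theta_i=\mult_p\Theta$. The ideal $\cJ(\Theta')$ is invariant under the $e$-th roots of unity, so
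$$\cJ(\Theta')=\bigoplus_{j=0}^{e-1}t^jI_j,\qquad I_0\subset\dots\subset I_{e-1}\subset\C\{u,v\}.$$
A change of variables in the integrals defining multiplier ideals shows that $I_{e-1}=\cJ(\Theta)$. Hence the colength $\lambda'$ of $\cJ(\Theta')$ is at least $e\lambda_p$.

\emph{Step 3.} Resolve $\Theta'$ by blowing up, successively, every point $q$ that lies on at least two branches. The branches are smooth, so each centre $q$ after the first lies on exactly one exceptional curve, that of its predecessor $q^-$. Let $w_q$ be the sum of the $\theta_i$ over the branches through $q$. Let $k_q$ be the number of centres up to and including $q$ on the path to $q$, and let $S_q$ be the sum of their weights. Then $f\in\cJ(\Theta')$ if and only if, for every $q$, the order of $f$ along the exceptional curve of $q$ is at least $\lfloor S_q\rfloor-k_q$.

If $w_q<1$, this condition follows from the one at $q^-$, and it is empty if $q$ is the first centre. If $w_q\geq1$, set
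$$\mu_q=\lfloor S_q\rfloor-\lfloor S_{q^-}\rfloor-1\geq0,$$
with $S_{q^-}=0$ for the first centre. The remaining conditions say that $f$ passes through these points with virtual multiplicities $\mu_q$. So
$$\lambda'\leq\sum_{w_q\geq1}\binom{\mu_q+1}{2}=\sum_{w_q\geq1}\phi(\mu_q+1).$$

Consider a maximal chain of consecutive centres lying on the same set of branches, with common weight $w\geq1$. Along it, $\mu_q+1$ equals $\lfloor w\rfloor$ or $\lfloor w\rfloor+1$, and $\sum(\mu_q+1)$ differs from $\sum w$ by less than $1$. The function $\phi$ is affine between these two integers, and the number of chains is bounded independently of $e$. Therefore $\lambda'\leq\sum_{w_q\geq1}\phi(w_q)+O(1)$ as $e\to\infty$.

Two branches pass together through exactly $\ord_t(z_i-z_j)=e\ord_u(z_i-z_j)$ centres. Apply (\ref{5.1}), divide by $e$, and let $e\to\infty$. We obtain
$$\lambda_p\leq\Big(1-\frac1{30M}\Big)\sum_{i<j}\theta_i\theta_j\ord_u(z_i-z_j).$$

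\emph{Step 4.} Sum over $p$. Let the components of $\Theta$ have degrees $n_\alpha$ and coefficients $\vartheta_\alpha$. Their equations are monic in $v$. Their resultants have degree at most $n_\alpha n_{\alpha'}$ in $u$, and their discriminants have degree at most $n_\alpha(n_\alpha-1)$. So the sums $\sum_{i<j}\theta_i\theta_j\ord_u(z_i-z_j)$ add up to at most
$$\sum_{\alpha<\alpha'}\vartheta_\alpha\vartheta_{\alpha'}n_\alpha n_{\alpha'}+\sum_\alpha\vartheta_\alpha^2\binom{n_\alpha}2\leq\frac{k^2}2 .\qedhere$$
\end{proof}

\begin{lem}\label{l5.2}
For $n=2$, we have $\displaystyle p_g\geq\frac{k^2}{60M(E)}-\frac{3k}2$.
\end{lem}

\begin{proof}
Let $\Theta=\frac1{12}\operatorname{div}(A^3+cB^2)$ for a general $c\in\C$. It has degree $k$. By minimality, the fixed components of the pencil have coefficient at most $5/6$. By Bertini's theorem, the moving components have coefficient $1/12$.

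At the base points of the moving part, and at the singular points of the reduced fixed part, we have $\mult_p\Theta=\min(\frac14\mult_pA,\frac16\mult_pB)$. At all other points $\mult_p\Theta\leq\frac56+\frac1{12}$. So Lemma \ref{l5.1} applies with $M=M(E)$, and
$$h^0\big(\cO(k-3)\otimes\cJ(\Theta)\big)\geq\frac{(k-1)(k-2)}2-\Big(1-\frac1{30M}\Big)\frac{k^2}2\geq\frac{k^2}{60M}-\frac{3k}2 .$$

A section $h$ of $\cO(k-3)\otimes\cJ(\Theta)$ defines a holomorphic three-form on $W|_\U$, locally equal to $h\,du\wedge dv\wedge dx/y$. By the rescaling used in Lemma \ref{l4.2}, the covolume of the period lattice is
$$O\big(\sigma^{-2}(1+|\log|\Delta||)\big)=O\big(|A^3+cB^2|^{-1/6}|\Delta|^{-2\epsilon}\big)$$
for every $\epsilon>0$. For small $\epsilon$ we have $\cJ(\Theta+\epsilon\operatorname{div}\Delta)=\cJ(\Theta)$. So the three-form is square integrable, and it extends holomorphically to a resolution of $W$.
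\end{proof}

\subsection{Proof of Theorem \ref{t1.1}}
Restrict $E$ to a very general plane in $\PP^n$. Independent points remain independent, the equation remains minimal with the same $k$, and $M(E)$ does not increase. Canonical singularities are preserved, by Bertini's theorem \cite[Lemma 5.17]{KM}. So we may assume $n=2$. Put $r=\rank E$.

(a) If $k\leq1100$, then $r<11000$ by (\ref{1.2}). If $k>1100$, then Theorem \ref{t1.3} and the equality in (\ref{4.1}) give
$$r\leq\frac{10944\,k^2}{(k-1)(k-2)}<10944\cdot1.003<11000 .$$

(b) Write $M=M(E)$. If $k\leq180M$, then $r<1800M$ by (\ref{1.2}). Otherwise Lemma \ref{l5.2} gives $p_g\geq k^2/(120M)$. By Theorem \ref{t1.3}, we then have $r\leq5472\cdot120M<7\cdot10^5M$. \qed

\begin{remark}
The bound in (a) holds whenever the locus where $\mult A\geq4$ and $\mult B\geq6$ has codimension at least three. Indeed, a general plane avoids this locus. On that plane, the divisor $\Theta$ of Lemma \ref{l5.2} has multiplicity less than $1$ everywhere. So $\cJ(\Theta)$ is trivial \cite[Proposition 9.5.13]{La}, and equality holds in (\ref{4.1}).
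\end{remark}

\section{Alexander Modules}

\subsection{Proof of Theorem \ref{t1.4}}
If $\VV$ is constant, then $h^1(\VV)=0$. Otherwise, we remove from $C$ the components with trivial local monodromy. This does not change the intersection cohomology. If $b<26\rho^2$, then Lemma \ref{l2.1} gives $h^1h^2\leq b^3\leq26\rho^4d^2$. So assume $b\geq26\rho^2$.

Write the eigenvalues of $T_i$ as $\exp(-2\pi\sqrt{-1}\,\theta_{ij})$, with $0\leq\theta_{ij}<1$. Exactly $a_i$ of the $\theta_{ij}$ are non-zero. Put $\|\theta\|=\min(\theta,1-\theta)$, so that $2\pi\|\theta\|\geq1-\cos2\pi\theta$. For $m\geq2$, the mean of the primitive $m$-th roots of unity is $\mu(m)/\varphi(m)\leq1/2$. Galois conjugation of $\VV$ does not change the numbers $h^j(\VV)$. Averaging over the conjugates, we may therefore assume that
\begin{equation}\label{6.1}
\sum_{i,j}d_i\|\theta_{ij}\|\geq\frac{b}{4\pi}>\frac b{13}.
\end{equation}

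Let $\Gamma$ be the monodromy group, acting on the stalk $\VV_0$. Let $g:Y\to X$ be the corresponding normal Galois covering, and let $\widetilde Y$ be an equivariant resolution. Then $IH^1(X,\VV)=(H^1(\widetilde Y)\otimes\VV_0)^\Gamma$. Complex conjugation of $\VV$ preserves (\ref{6.1}). By the Hodge decomposition, we may thus also assume that
$$\Lambda=\big(H^0(\widetilde Y,\Omega^1)\otimes\VV_0\big)^\Gamma$$
has dimension $r\geq h^1(\VV)/2$.

The sheaf $\cB_0=(g_*\cO_Y\otimes\VV_0)^\Gamma$ is reflexive, hence locally free. Near a general point of $C_i$, it has a frame $u^{\theta_{ij}}v_j$, where the $v_j$ are multivalued horizontal sections. So $\deg\cB_0=-\sum d_i\theta_{ij}<-b/13$.

Let $\Sol\subset\cB_0|_\U$ be the local system of primitives of the forms in $\Lambda$. It is an extension of the constant sheaf $\Lambda$ by $\VV$. Condition (i) of Definition \ref{d2.4} holds because $H^1(\widetilde Y)$ injects into $H^1(g^{-1}\U)$. Condition (ii) follows by averaging a local primitive on $Y$ over the inertia group. Condition (iii) holds because $\theta_{ij}<1$.

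Let $\cA\subset\cB_0^\vee$ be the maximal destabilizing subsheaf. It is a semistable vector bundle of slope greater than $b/(13\rho)$. By the Grauert--M\"ulich--Spindler theorem \cite[Chapter II, \S2.1]{OSS}, consecutive degrees in its splitting on a general line differ by at most one. So they are all at least
$$\frac b{13\rho}-\rho\geq\frac b{26\rho}.$$
Composing with $\cB_0\to\cA^\vee$ gives a system of $r$ integrals with values in $\cA^\vee$. Apply Theorem \ref{t1.2} with $\beta=26\rho$, and use $h^2\leq b^2$. We obtain
$$h^1h^2\leq2rh^2\leq2\big(4\beta^2+2\beta(\rho+1)\big)b^2\leq5616\,\rho^2b^2 .$$
Since $b\leq\rho d$, the theorem follows. \qed

\subsection{Application}
Let $f:\C^2\to\C$ be a reduced polynomial of degree $d$ whose zero set is transversal to the line at infinity, and let $\delta_1(t)$ be its Alexander polynomial. Let $F$ be the Milnor fibre of the homogenization of $f$. The multiplicities of the roots of $\delta_1$ are constrained by the lowest weight part $W_2H^2(F)$ of the mixed Hodge structure on $H^2(F)$.

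\begin{cor}
If $\lambda\neq1$ is a root of $\delta_1(t)$ of multiplicity $e_\lambda$, then
$$e_\lambda\cdot\dim W_2H^2(F)_\lambda\leq6000\,d^2 .$$
\end{cor}

\begin{proof}
By \cite[Corollary 6.5]{Liu}, the first Alexander module is $H_1(F)$. Let $C$ be the projective closure of $f^{-1}(0)$. Then $F$ is a $d$-fold cyclic covering of $\U$, and $H^j(F)_\lambda=H^j(\U,\VV)$ for a local system $\VV$ of rank one. Its local monodromy around each $C_i$ has no invariants, so $e_\lambda=h^1(\VV)$.

The space $W_2H^2(F)$ is the image of the second cohomology of a smooth compactification of $F$. By the decomposition theorem, as in Lemma \ref{l4.1}, its $\lambda$-eigenspace is a quotient of $IH^2(X,\VV)$. Now apply Theorem \ref{t1.4}.
\end{proof}

\begin{example}\label{e6.2}
Let $C$ be the union of $e$ smooth members of a general pencil of curves of degree $a\geq3$, with $e$ even. Let $\VV$ have rank one and monodromy $-1$ around each component. Then $d=ea$. Pulling back from $\PP^1$ gives $h^1(\VV)\geq e-2$. Formula (\ref{2.1}) gives $h^2(\VV)\geq ea(a-3)$. Hence
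$$h^1(\VV)\,h^2(\VV)\geq\Big(1-\frac2e\Big)\Big(1-\frac3a\Big)d^2 .$$
So in rank one, Theorem \ref{t1.4} is optimal up to the value of the constant.
\end{example}

\end{document}
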